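\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,left=3cm,right=3cm,bottom=3.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Note}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\V}{\mathbb{V}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\hn}{\hat\nabla}
\newcommand{\hD}{\hat D}
\newcommand{\En}{\mathcal{E}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sH}{\mathsf{H}}

\title{Volume defects and Einstein desingularizations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

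\begin{document}

\begin{abstract}
We prove obstructions to the desingularization of Einstein orbifolds which hold in every dimension, allow nonisolated singularities, and assume nothing about the curvature or the bubbles of the degenerating metrics. Consider a closed singular orbifold which is either hyperbolic with smooth singular set or spherical with isolated singularities. We show that every nearby smooth Einstein manifold with the same Einstein constant has strictly smaller volume. Hence such an orbifold never lies in the closure of a connected component of a moduli space of Einstein metrics. We also show that a closed hyperbolic orbifold with singularities $\mathbb{R}^{n-4}\times\mathbb{R}^4/\mathbb{Z}_2$ is not the limit of any sequence of spin Einstein manifolds, although it is such a limit locally when $n\geqslant5$. This answers, for these orbifolds, a question of Ozuch on codimension $4$ singularities.
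\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Noncollapsed Gromov-Hausdorff limits of Einstein $n$-manifolds are smooth away from a set of codimension $4$ \cite{cn}, and the simplest singular limits are orbifolds. Anderson \cite{andsurv} raised the converse question of which Einstein orbifolds are limits of smooth Einstein manifolds. This is a question about the boundary of the moduli space $\mathbf{E}(M)$ of unit-volume Einstein metrics on a closed manifold $M$.

\subsection*{Desingularizations beyond dimension $4$}

In dimension $4$, a first obstruction was found by Biquard \cite{biq}. Building on \cite{ozu12}, Ozuch \cite{ozu} proved that spherical and hyperbolic orbifolds with a singularity $\mathbb{R}^4/\mathbb{Z}_2$ are not limits, and he conjectured the same for all isolated singularities. Huang and Ozuch \cite{ho} proved this conjecture in dimension $4$.

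The approach of \cite{ozu12,ozu} describes the degenerating metrics as gluings of finitely many Ricci-flat ALE spaces. In higher dimension such a description needs a bound on $\int|\mathrm{Rm}|^{n/2}$. The obstructions of Morteza and Viaclovsky \cite{mv} and of Yao \cite{yao} belong to this regime. The bound is a strong restriction. In particular it excludes nonisolated singularities, and the first question of \cite{ozu} asks whether there are obstructions for cones such as $\mathbb{R}^k\times\mathbb{R}^4/\mathbb{Z}_2$. Without the bound, no description of the degeneration is available.

We say that an $n$-orbifold has \emph{smooth singular set} if every component of its singular set is a closed manifold, along which the orbifold is modeled on
$$\mathbb{R}^k\times\mathbb{R}^m/\Gamma,\qquad k+m=n,$$
for a nontrivial finite group $\Gamma\subset O(m)$ acting freely on $\mathbb{S}^{m-1}$. The data $k,m,\Gamma$ may depend on the component, and isolated singularities are the case $k=0$. We always assume $m\geqslant4$, since otherwise the orbifold is not a limit by \cite{cn}. All of our manifolds and orbifolds are connected.

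\subsection*{The volume defect of a desingularization}

Our first result makes no assumption on the topology or the curvature of the smooth manifolds.

\begin{thm}\label{thm volume}
Let $(M_o,g_o)$ be a closed singular $n$-orbifold of constant curvature $\kappa=\pm1$. Assume that its singular set is smooth if $\kappa=-1$, and finite if $\kappa=1$. Then there exists $\epsilon>0$ such that every closed $n$-manifold $(M,g)$ with
$$\Ric(g)=(n-1)\kappa\, g\quad\text{and}\quad d_{GH}\big((M,g),(M_o,g_o)\big)<\epsilon$$
satisfies $\Vol(M,g)<\Vol(M_o,g_o)$.
\end{thm}

This follows from an asymptotic formula for the difference of the two volumes, Theorem \ref{thm formula}. The Einstein constant does not vary on a connected component of $\mathbf{E}(M)$ \cite[12.52]{bes}, and the volume is continuous along noncollapsed sequences \cite{cc}. Hence we have the following consequence.

\begin{cor}\label{cor component}
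For such an orbifold and any closed $n$-manifold $M$, no multiple of $g_o$ lies in the Gromov-Hausdorff closure of a connected component of $\mathbf{E}(M)$. In particular, $(M_o,g_o)$ is not the limit of a continuous family of smooth Einstein metrics.
\end{cor}

This proves the conjecture of \cite{ozu} for continuous desingularizations in every dimension. In the hyperbolic case it extends that statement to nonisolated singularities.

\subsection*{Spin desingularizations of hyperbolic orbifolds}

Our second result concerns arbitrary sequences. If the manifolds are spin, they induce a spin structure on the regular part of the limit, hence a lift of each group $\Gamma$ to $\mathrm{Spin}(m)$.

\begin{thm}\label{thm spin}
Let $(M_o,g_o)$ be a closed singular hyperbolic $n$-orbifold with smooth singular set. There is no sequence of closed spin $n$-manifolds $(M_j,g_j)$ with $\Ric(g_j)=-(n-1)g_j$ which converges to $(M_o,g_o)$ and for which the induced lift of every $\Gamma$ fixes a nonzero spinor.
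\end{thm}

The last condition is automatic if $\Gamma=\{\pm1\}$, and also if $\Gamma\subset SU(m/2)$ has no subgroup of index $2$. In the setting of the question of \cite{ozu}, we obtain:

\begin{cor}
A closed singular hyperbolic $n$-orbifold whose singularities are all of type $\mathbb{R}^{n-4}\times\mathbb{R}^4/\mathbb{Z}_2$ is not a limit of spin $n$-manifolds with $\Ric=-(n-1)g$.
\end{cor}

\begin{exmp}
Such orbifolds exist for all $n\geqslant4$. Take a principal congruence subgroup of large prime level in the orthogonal group of $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$ over $\mathbb{Z}[\sqrt2]$, and adjoin the involution changing the signs of the last four coordinates. The nontrivial torsion elements are involutions congruent to this one. They have the same trace, hence a fixed set of codimension $4$.
\end{exmp}

\begin{rem}
For $k\geqslant1$ the obstruction is global. If $\mathbf{eh}$ is the Eguchi-Hanson metric, the complete spin Einstein metrics $dt^2+e^{2t}(g_{\mathbb{R}^{k-1}}+\epsilon^2\mathbf{eh})$ converge to $\mathbb{H}^{k+4}/\mathbb{Z}_2$ as $\epsilon\to0$. The sign of the curvature matters too. Smooth Kähler-Einstein cubic surfaces degenerate to $\mathbb{CP}^2/\mathbb{Z}_3$ \cite{oss}, so the associated Sasaki-Einstein $5$-manifolds converge with constant volume to a spherical orbifold which is singular along three circles.
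\end{rem}

\begin{rem}
Two cases are left open. We do not exclude sequences which fail the spin hypothesis and whose volumes approach that of the orbifold from below. We also do not treat singular sets with intersecting strata.
\end{rem}

\subsection*{Preserved quantities without bubbles}

Near its singular set, the orbifold carries functions $Y$ with $\nabla^2Y+\kappa Yg=0$ and, in the spin case, Killing spinors. On the smooth manifold we solve the traces of these equations, and we call \emph{energy} the squared $L^2$-norm of the failure of the full equations. The proof has two steps.

First, we find divergence identities in which the energy density appears with a sign. Their fluxes only involve the region where the convergence is smooth. They can therefore be evaluated on the orbifold, up to errors which are quadratic in the perturbation of that region. Second, we show that the energy is much larger than these errors. Otherwise we would obtain a nontrivial infinitesimal Einstein deformation with removable singularities, contradicting the rigidity of the orbifold.

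Several ingredients come from earlier work. Harmonic approximations of functions with prescribed Hessian are central in the theory of Cheeger and Colding \cite{cc}. Biquard and Hein \cite{bh} expressed the renormalized volume of an ALE space as the squared norm of a traceless Hessian, and that tensor carries the obstruction of \cite{ozu}. We use the Bianchi identity as in the Pohozaev identities of \cite{sch,her,ozu}. The spinorial part is based on Witten's argument \cite{wit}, applied to ALE spaces in \cite{nak} and to hyperbolic geometry in \cite{mo,ad}.

\section{Potentials and spinors near the singular set}

\begin{note}
We write $\Delta=\tr\nabla^2$. Repeated indices $l$ are summed over an orthonormal frame $(e_l)$, and $i=\sqrt{-1}$.
\end{note}

\subsection{Potentials}

Let $\eta=\kappa\,dx_0^2+dx_1^2+\dots+dx_n^2$, and let $(\X^n,g_o)$ be the sphere or the upper hyperboloid $\{\eta(x,x)=\kappa\}$. Let $\V=\{x_{k+1}=\dots=x_n=0\}$, identified with its dual by $\eta$. We call $\X^n\cap\V$ the \emph{axis} and denote by $r$ the distance to it. The group $\Gamma$ acts on the last $m$ coordinates. The projection $Y_o:\X^n\to\V$ satisfies
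$$\nabla^2Y_o+\kappa Y_og_o=0,\qquad \nabla_lY_o\otimes\nabla_lY_o+\kappa Y_o\otimes Y_o=\eta,$$
and $\kappa\eta(Y_o,Y_o)$ equals $\cos^2r$ or $\cosh^2r$.

A \emph{configuration} is a metric $g$ together with a section $Y$ of a flat bundle with fiber $(\V,\eta)$, such that $s:=\kappa\eta(Y,Y)$ is close to $1$. If $\kappa=-1$, we require $Y$ to be future-pointing. The \emph{model} is $(g_o,Y_o)$ near the axis. We set $\hat y=Y/\sqrt s$, decompose vectors as $v=v^0\hat y+v^\perp$, and use the norm $|v|^2=(v^0)^2+\eta(v^\perp,v^\perp)$. Define
\begin{gather*}
E=\Ric(g)-(n-1)\kappa g,\qquad F=\Delta Y+n\kappa Y,\\
o=\nabla^2Y+\kappa Yg,\qquad \beta=\nabla_lY\otimes\nabla_lY+\kappa Y\otimes Y-\eta .
\end{gather*}
All four vanish on the model.

On $\mathbb{R}\oplus TM$, consider the connection
\begin{equation}\label{tractor}
\hn_X(f,V)=\big(Xf-g(V,X),\ \nabla_XV+\kappa fX\big).
\end{equation}
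It preserves the form $\kappa f^2+|V|^2$. When $E=0$, its curvature is the Weyl tensor $W$. The section $\mathcal{Y}=(Y,\nabla Y)$ satisfies $\beta=\langle\mathcal{Y},\mathcal{Y}\rangle-\eta$ and
\begin{equation}\label{Y tractor}
\hn\mathcal{Y}=(0,o),\qquad \hn_l\hn_l\mathcal{Y}=\big(-F,\ \nabla F+E(\nabla Y)\big).
\end{equation}
Hence, with products symmetrized in $\V\otimes\V$,
\begin{equation}\label{bochner}
\tfrac12\Delta\beta=\langle o,o\rangle-\kappa FY+\langle\nabla F+E(\nabla Y),\nabla Y\rangle .
\end{equation}
For a function $Q$ on $\V$, the chain rule gives
\begin{equation}\label{chain}
\Delta(Q(Y))=(\mathcal{L}Q)(Y)+\partial^2Q\cdot\beta+\partial Q\cdot F,
\end{equation}
where $\mathcal{L}=(\eta^{ab}-\kappa Y^aY^b)\partial_a\partial_b-n\kappa Y^a\partial_a$.

\subsection{Spinors}\label{sec spinors}

This subsection is only needed for Theorem \ref{thm spin}, and we take $\kappa=-1$ in it. Let $S$ be the complex spinor bundle. When $n$ is odd we take the sum of the two spinor bundles, so that $S$ is always $\mathbb{Z}_2$-graded. Clifford multiplication by $iX$ is Hermitian and odd, with square $|X|^2$. With $D$ the Dirac operator, set
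$$\hn_X=\nabla_X+\tfrac i2X\cdot,\qquad \hD=e_l\cdot\hn_l=D-\tfrac{in}2,\qquad \hD^*=D+\tfrac{in}2 .$$
On $\mathbb{H}^n$ the connection $\hn$ is flat.

Assume that $\Gamma$ is lifted to $\mathrm{Spin}(m)$ and fixes a nonzero spinor. The space $\mathbb{E}$ of $\Gamma$-invariant $\hn$-parallel spinors on $\mathbb{H}^n$ then has dimension $d>0$. A basis $\psi_o=(\psi_{o,A})_{A\leqslant d}$ of $\mathbb{E}$ is the same as the tautological section of $S\otimes\mathbb{E}^*$. Solutions of $\nabla_X\phi=\frac i2X\cdot\phi$ have constant inner products with the $\psi_{o,A}$. Let $\phi=(\phi^A)$ be the dual basis of $\Gamma$-invariant solutions.

For $v\in\V$, let $V=-\eta(v,Y_o)$. Since $\nabla^2V=Vg_o$, the spinors $(V-i\nabla V\cdot)\phi^A$ are $\hn$-parallel. There is therefore a constant matrix $\sH(v)$, linear in $v$, such that
\begin{equation}\label{def H}
\sH(v)\psi_o=(V-i\nabla V\cdot)\phi .
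\end{equation}
Pairing with $\phi$ shows that $\sH(v)$ is a Hermitian form on $\mathbb{E}^*$. It is positive when $v$ is future timelike, because then $V>|\nabla V|$.

A configuration now also includes a section $\psi$ of $S$ twisted by a flat bundle with fiber $\mathbb{E}^*$, such that $\sH$ is parallel. We write $(\psi,\psi')=\frac1d\operatorname{Re}\sum_A\langle\psi_A,\psi'^A\rangle$ and measure twisted spinors by $|\psi|^2=(\psi,\sH(\hat y)\psi)$. Define a symmetric $\V$-valued pairing $[\,\cdot\,,\cdot\,]$ and a bilinear map $\mathsf{b}$ by
$$-\eta([\psi,\psi'],v)=(\psi,\sH(v)\psi'),\qquad \mathsf{b}(\psi,\psi')=\big([\psi,\psi'],\ -[\psi,ie_l\cdot\psi']e_l\big).$$
The Clifford relations show that $\mathsf{b}$ is parallel for the two connections $\hn$. We set
\begin{gather*}
\tau=\hn\psi,\qquad\theta=\hD\psi,\qquad \mathcal{Z}=(Z,N)=\mathsf{b}(\psi,\psi),\\
(z,\sn)=\mathcal{Z}-\mathcal{Y},\qquad \varsigma=\langle\mathcal{Z}-\mathcal{Y},\mathcal{Y}\rangle=\sn_l\otimes\nabla_lY-z\otimes Y .
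\end{gather*}

On the model $(g_o,Y_o,\psi_o)$ we have $\mathcal{Z}=\mathcal{Y}$. Indeed, on the axis, $\sum_A\langle\psi_{o,A},iX\cdot\phi^A\rangle$ is the trace of $iX\cdot$ composed with the projection onto $S^\Gamma$. It vanishes by the grading, so \eqref{def H} gives $Z=Y_o$ on the axis. A $\Gamma$-invariant solution of $\nabla^2Z=Zg_o$ is determined by its restriction to the axis, and the claim follows.

Lichnerowicz's formula gives
\begin{equation}\label{psi tractor}
\hn_l\hn_l\psi=\tfrac14(\tr E)\psi-\hD^*\theta+i\theta .
\end{equation}
From $\hn\mathcal{Z}=2\mathsf{b}(\tau,\psi)$ and \eqref{psi tractor}, we obtain
\begin{align}
\dv N&=nZ-2[i\theta,\psi],\label{div N}\\
\tfrac12(\Delta-n)Z&=[\tau_l,\tau_l]+\tfrac14(\tr E)Z-[i\theta+\hD^*\theta,\psi].\label{witten}
\end{align}

Finally, let $\mathcal{S}$ be the space of fields $(f_1(s)+f_2(s)\,i\nabla s\cdot)\phi$ on the model, with $f_1,f_2$ real analytic near $s=1$. One computes
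\begin{equation}\label{radial dirac}
i\hD^*\big((f_1+f_2\,i\nabla s\cdot)\phi\big)=\dv(f_2\nabla s)\,\phi+\big(f_1'-(n-1)f_2\big)\,i\nabla s\cdot\phi .
\end{equation}
Thus $\mathcal{S}$ is stable under $iD$ and under $i\nabla s\cdot$. For a basis $(v_a)$ of $\V$, equation \eqref{def H} gives
\begin{equation}\label{in S}
\sH(Y_o)\psi_o=(s-\tfrac i2\nabla s\cdot)\phi,\qquad \sum_a(Y_o^a+i\nabla Y_o^a\cdot)\,\sH(v_a)\psi_o=(k+1)\phi .
\end{equation}

\section{Balance laws}

We call $E,F,\theta$ the \emph{errors} of a configuration, and we say that it is \emph{exact} if they vanish. We set
$$e=|o|^2+|\tau|^2,\qquad b=|\beta|+|z|+|\sn| .$$
When there is no spinor, all terms involving it are omitted. On an exact configuration with $|\nabla Y|$ and $|\psi|$ bounded, the formulas for $\hn\mathcal{Y}$ and $\hn\mathcal{Z}$ give
\begin{equation}\label{grad b}
|\nabla b|\leqslant C(\sqrt e+b).
\end{equation}

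\begin{defn}
A \emph{balance law} is an identity
\begin{equation}\label{law}
\dv J=\mathsf{Q}+c+\langle E,\sq\rangle+\eta(F,\Xi)+(\theta,\chi)+\mathsf{R}
\end{equation}
valid for all configurations, with the following properties.
\begin{enumerate}
\item $c$ is a constant, $\mathsf{Q}$ is a combination of $|o^0|^2$, $|o^\perp|^2$ and $|\tau|^2$ with constant coefficients, and $J,\sq,\Xi,\chi,\mathsf{R}$ are natural local expressions in the configuration and its derivatives.
\item $\mathsf{R}$ and its first variation vanish at the model. On exact configurations with $|\nabla Y|$ and $|\psi|$ bounded, $|\mathsf{R}|\leqslant C(b^2+|s-1|\,e)$.
\item On the model, $\sq$ is an analytic tensor invariant under the isometries preserving the axis, $\Xi=\xi(s)Y_o$ with $\xi$ analytic, and $\chi\in i\mathcal{S}$.
\end{enumerate}
The \emph{symbol} of the law is the right-hand side of \eqref{law} without $\mathsf{R}$, with $\sq,\Xi,\chi$ replaced by their values on the axis of the model.
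\end{defn}

On the axis we split $g_o=g_\Sigma+g_N$ into tangential and normal parts. Symbols are then expressed in terms of $\tr E$, $\tr_\Sigma E:=\langle E,g_\Sigma\rangle$, $F^0$ and $\theta^0:=(\theta,i\phi)$.

\subsection{Removing linear terms}

A \emph{radial weight} is a function of $Y$ of one of the types $f(s)$, $f(s)Y$ or $f_1(s)Y\otimes Y+f_2(s)\eta$, with coefficients analytic near $s=1$.

\begin{lem}\label{lem ode}
For every radial weight $\mathsf{m}$ and every $\lambda\in\mathbb{R}$, the equation $\mathcal{L}Q+\lambda Q=\mathsf{m}$ has a unique radial solution of the same type whose coefficients take prescribed values at $s=1$.
\end{lem}

\begin{proof}
The operator $\mathcal{L}$ acts triangularly on the coefficients. Each diagonal entry has the form $4\kappa s(1-s)f''+a_1(s)f'+a_0(s)f$, with $a_0,a_1$ polynomials and $a_1(1)=-2\kappa m$. So $s=1$ is a regular singular point with exponents $0$ and $1-m/2$, and the Frobenius method applies.
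\end{proof}

\begin{lem}\label{lem remove}
Suppose that an identity has the form of a balance law, except for additional terms $\langle\mathsf{m}(Y),w\rangle$ with $\mathsf{m}$ radial and $w\in\{\beta,z,\varsigma\}$. Then there is a balance law with the same symbol.
\end{lem}

\begin{proof}
Let $\lambda=-n$ if $w=z$, and $\lambda=0$ otherwise. By \eqref{Y tractor}, \eqref{bochner}, \eqref{psi tractor} and \eqref{witten}, the expression $(\Delta+\lambda)w$ is the sum of a quadratic form in $(o,\tau)$ and of terms which are linear in the errors and their first derivatives.

Solve $\mathcal{L}Q+\lambda Q=\mathsf{m}$ with $Q=0$ at $s=1$. By \eqref{chain},
$$\dv\big(\langle Q,\nabla w\rangle-\langle\nabla Q,w\rangle\big)=\langle Q,(\Delta+\lambda)w\rangle-\langle\mathsf{m},w\rangle-\langle\partial^2Q\cdot\beta+\partial Q\cdot F,w\rangle .$$
Adding this identity cancels $\langle\mathsf{m},w\rangle$. The last term and the quadratic form go into $\mathsf{R}$. We move the derivatives off the errors by adding a divergence. The resulting contributions to $\sq,\Xi,\chi$ are linear in $Q(Y)$ and $\nabla(Q(Y))$. They vanish on the axis, because $Q(Y_o)=\mathcal{O}(r^2)$.

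It remains to check property (3). For $\sq$ and $\Xi$ it holds because on the model they are built from $Y_o$, $\eta$ and $g_o$. The terms containing $\theta$ have the form $(i\theta,\alpha)$ or $(\hD^*\theta,\alpha)$, and on the model $\alpha\in\mathcal{S}$ by \eqref{in S}. They therefore contribute elements of $i\mathcal{S}$ to $\chi$.
\end{proof}

\subsection{Four laws}

\begin{prop}\label{prop laws}
For all $q_0,q_1\in\mathbb{R}$, there are balance laws with symbols
\begin{gather}
q_0|o^0|^2+q_1|o^\perp|^2+q_1\tr_\Sigma E+\big((m-1)\kappa q_0+kq_1\big)F^0,\tag{L1}\\
1-\tfrac\kappa mF^0 .\tag{L2}
\end{gather}
In the setting of Section \ref{sec spinors}, there are also balance laws with symbols
\begin{gather}
|\tau|^2+\tfrac14\tr E-\tfrac12F^0+(k+1)\theta^0,\tag{L3}\\
2\theta^0-F^0 .\tag{L4}
\end{gather}
\end{prop}

\begin{proof}
At a point of the axis, let $(e_p)_{p\leqslant k}$ be an orthonormal tangential frame and let $v_p=\nabla_pY_o$. The $v_p$ form an orthonormal basis of $\hat y^\perp$, and the normal derivatives of $Y_o$ vanish.

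(L1) Let $Q$ be the radial solution of $\mathcal{L}Q=0$ which equals $q_0\,\hat y\otimes\hat y+q_1(\eta-\kappa\,\hat y\otimes\hat y)$ at $s=1$. Compute the divergence of $\frac12(\langle Q,\nabla\beta\rangle-\langle\nabla Q,\beta\rangle)-Q(F,\nabla Y)$ by \eqref{bochner} and \eqref{chain}. Up to terms admissible in $\mathsf{R}$, it equals
$$Q(o,o)+E_{ll'}Q(\nabla_lY,\nabla_{l'}Y)+(n-1)\kappa\,Q(F,Y)-(\nabla_lQ)(F,\nabla_lY).$$
On the axis we have $Q(F,Y)=q_0F^0$ and $\nabla_pQ=(q_0-\kappa q_1)(v_p\otimes\hat y+\hat y\otimes v_p)$. The last term is therefore $-k(\kappa q_0-q_1)F^0$, and we find (L1).

(L2) Solve $\mathcal{L}f=1$ for a scalar radial weight $f$. Then $f'(1)=-\kappa/(2m)$. On the axis, $\partial f\cdot F=2f'(1)F^0$. We conclude by \eqref{chain} and Lemma \ref{lem remove}.

(L3) By \eqref{witten}, the divergence of $\frac12(\eta(Z,\nabla Y)-\eta(\nabla Z,Y))$ is
$$(\tau_l,\sH(Y)\tau_l)-\tfrac14(\tr E)\,\eta(Z,Y)+\tfrac12\eta(Z,F)-\big(i\theta+\hD^*\theta,\sH(Y)\psi\big).$$
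Up to a divergence, the last term equals $\big(\theta,\ i\sH(Y)\psi-\hD(\sH(Y)\psi)\big)$. On the axis, \eqref{def H} gives $\sH(Y_o)\psi_o=\phi$ and $\sH(v_p)\psi_o=ie_p\cdot\phi$. Hence
$$\hD(\sH(Y_o)\psi_o)=\sum_pe_p\cdot\sH(v_p)\psi_o=-ik\phi,$$
and we find (L3).

(L4) By \eqref{div N}, we have $\dv\sn=nz-2[i\theta,\psi]-F$. Thus
$$-\dv\eta(\sn,Y)=-(n+1)\eta(z,Y)-\tr_\eta\varsigma+2\big(\theta,i\sH(Y)\psi\big)+\eta(F,Y),$$
and Lemma \ref{lem remove} gives (L4).
\end{proof}

\subsection{Laws which reduce to the Bianchi identity}

For a symmetric $2$-tensor $h$, let $Gh=h-\frac12(\tr h)g_o$. For a vector field $X$, let $\delta^*X=\frac12\mathcal{L}_Xg_o$.

\begin{lem}\label{lem bianchi}
Suppose that a balance law has symbol
\begin{equation}\label{good symbol}
\mathsf{Q}+c+c'\tr E+x\big\langle E,\,g_N-\tfrac m2g_o\big\rangle,\qquad c'=\frac{c}{2(n-1)\kappa},\quad x\in\mathbb{R}.
\end{equation}
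Then, on the model, $\Xi=0$, $\chi=0$ and $\sq=c'g_o+G\delta^*X$ for a smooth radial vector field $X$.
\end{lem}

\begin{proof}
Apply the law to a compactly supported variation $(h,\dot Y,\dot\psi)$ of the model, integrate, and differentiate. With dots denoting first variations, we obtain
$$\int\Big(\tfrac c2\tr h+\langle\dot E,\sq\rangle+\eta(\dot F,\Xi)+(\dot\theta,\chi)\Big)=0 .$$
Varying only $\psi$ gives $\hD^*\chi=0$. Write $\chi=i(f_1+f_2\,i\nabla s\cdot)\phi$. By \eqref{radial dirac}, the radial field $f_2\nabla s$ is divergence-free and regular, so $f_2=0$ and $f_1$ is constant. Since $\chi$ vanishes on the axis, $\chi=0$. Varying only $Y$ gives $(\mathcal{L}+n\kappa)\Xi=0$, so $\Xi=0$ by Lemma \ref{lem ode}.

Let $E'$ be the linearization of $E$ at $g_o$. We have $\int\tr E'(h)=-(n-1)\kappa\int\tr h$. Varying the metric therefore shows that $\sq-c'g_o$ is in the kernel of the adjoint of $E'$. The operator $GE'$ is self-adjoint, so $\sq-c'g_o=G\bar q$ with $E'(\bar q)=0$. On the axis, $\bar q=x\,g_N$.

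Choose a radial field $X=(xr+\mathcal{O}(r^3))\partial_r$ such that $\bar q-\delta^*X$ has no $dr^2$ component. This tensor vanishes on the axis. It is a variation $(A,B)\mapsto(A(1+ta_1),B(1+ta_2))$ of the metric $dr^2+A^2g_{\mathbb{S}^{m-1}}+B^2g_{\X^k}$, with $a_1,a_2$ analytic and vanishing at $r=0$. If they are $\mathcal{O}(r^p)$ with $p\geqslant2$, the components of the linearized Einstein equation along the axis and along $\partial_r$ give
$$a_2''+\tfrac{m-1}ra_2'=\mathcal{O}(r^p),\qquad (m-1)\big(a_1''+\tfrac2ra_1'\big)+ka_2''=\mathcal{O}(r^p).$$
(If $k=0$, there is no $a_2$.) Thus their coefficients of order $p$ vanish. By induction $a_1=a_2=0$, and $\bar q=\delta^*X$.
\end{proof}

\section{The energy of a degenerating sequence}\label{sec energy}

Let $(M_o,g_o)$ be a closed singular orbifold of constant curvature $\kappa=\pm1$ with smooth singular set $\Sigma$, and let $r=d(\cdot,\Sigma)$. Let $(M_j,g_j)$ be closed $n$-manifolds with $\Ric(g_j)=(n-1)\kappa g_j$ which converge to it. In the setting of Theorem \ref{thm spin}, we pass to a subsequence along which the induced spin structure is constant.

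By \cite{and,cc}, the volumes converge and the convergence is smooth away from $\Sigma$. We use embeddings $\Phi_j$ to identify compact subsets of $M_o\setminus\Sigma$ with subsets of $M_j$, and we set $h_j=\Phi_j^*g_j-g_o$. Fix a small $\rho>0$, and let
$$U=\{r\leqslant4\rho\},\qquad U_j=M_j\setminus\Phi_j(\{r>4\rho\}).$$
We make no assumption on the topology or the curvature of $U_j$.

\begin{note}
Estimates are meant for $j$ large depending on $\rho$. The constants $C$ do not depend on $\rho$ or $j$, and $\epsilon(\rho)$ denotes a quantity tending to $0$ with $\rho$. The notations $\mathcal{O}_\rho$ and $o_\rho$ refer to $j\to\infty$ with $\rho$ fixed.
\end{note}

The manifolds $M_j$ satisfy a uniform Sobolev inequality \cite{gal}, and $\Vol(U_j)\leqslant C\rho^4$. Combining these facts with a cut-off in the collar $\{3\rho\leqslant r\leqslant4\rho\}$, we obtain, for all Lipschitz functions $f$,
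\begin{equation}\label{poincare}
\int_{U_j}f^2\leqslant\epsilon(\rho)\Big(\int_{U_j}|\nabla f|^2+\rho^{-1}\int_{\partial U_j}f^2\Big).
\end{equation}
The same inequality holds on $U$.

Let $W_j$ be the Weyl tensor of $g_j$ and let $w_j=\sup_{\{r\geqslant\rho/2\}}|W_j|$. For large $j$ we have $w_j>0$. Otherwise $g_j$ would have constant curvature by analyticity, and the limit would be smooth. By Lemma \ref{lem gauge} in the appendix, we may choose $\Phi_j$ so that
\begin{equation}\label{gauge}
\|h_j\|_{C^{10}(\{r\geqslant\rho\})}=\mathcal{O}_\rho(w_j).
\end{equation}

\subsection{Exact configurations}

Each component of $U$ is the quotient of a tube around the axis by a discrete group, in which $\Gamma$ is the subgroup fixing the axis pointwise. Since $\Gamma$ acts trivially on $\V$ and $\mathbb{E}$, these spaces define flat bundles over $\Sigma$. We pull them back by the projection $\pi:U\to\Sigma$, and $Y_o,\psi_o$ become global sections.

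There are smooth maps $\pi_j:U_j\to\Sigma$ with $|d\pi_j|\leqslant C$ which converge uniformly to $\pi$ and agree with it on $\{r\geqslant\rho/4\}$. To construct them, embed $\Sigma$ in a Euclidean space and compose $\pi$ with a Gromov-Hausdorff approximation. Average the result with a partition of unity at a scale tending slowly to $0$, patch with $\pi$, and project back to $\Sigma$. We pull back the flat bundles by $\pi_j$. On $\{r\geqslant\rho\}$, the tangent and spinor bundles of $g_j$ and $g_o$ are identified isometrically in the usual way.

\begin{lem}\label{lem solve}
For $\rho$ small and $j$ large, there is a unique exact configuration $(g_j,Y_j,\psi_j)$ on $U_j$ with
$$Y_j=Y_o\quad\text{and}\quad(1-i\nu\cdot)(\psi_j-\psi_o)=0\quad\text{on }\partial U_j,$$
where $\nu$ is the unit normal. It converges to the model smoothly away from $\Sigma$, and
$$|s-1|\leqslant C\rho^2,\qquad|\nabla Y_j|+|\psi_j|\leqslant C .$$
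The corresponding homogeneous boundary value problems on $U$ have no nonzero solution.
\end{lem}

\begin{proof}
For the moment, equip the flat bundles with the positive metrics determined by $Y_o\circ\pi_j$. Their covariant derivatives are bounded. Each flat connection is thus the sum of a metric connection and a bounded symmetric $1$-form $\vartheta$, and the metric connection has curvature $-\vartheta\wedge\vartheta$, which is bounded.

By \eqref{poincare}, the Dirichlet problem for $\Delta+n\kappa$ is coercive when $\rho$ is small. This gives $Y_j$, with a uniform $H^1$ bound. In local flat trivializations, the components of $Y_j$ solve $\Delta f=-n\kappa f$. The mean value inequality and the gradient estimate of \cite{cy} bound $Y_j$ and $\nabla Y_j$. Any limit solves the same problem on $U$, so $Y_j\to Y_o$ uniformly. In particular, $|s-1|\leqslant C\rho^2$ and $Y_j$ oscillates by at most $C\rho$ on balls of radius $\rho$. The gradient estimate at that scale gives $|\nabla Y_j|\leqslant C$.

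The two conditions $i\nu\cdot\xi=\pm\xi$ are elliptic boundary conditions for a Dirac operator, and they are adjoint to each other \cite{bb}. Let $D^u$ be the Dirac operator of the metric connection $\nabla^u$. It differs from $\hD$ and from its adjoint by bounded endomorphisms. The boundary Dirac operator anticommutes with $\nu\cdot$. Under either condition, the integrated Lichnerowicz formula therefore gives
$$\int_{U_j}|D^u\xi|^2\geqslant\int_{U_j}\big(|\nabla^u\xi|^2-C|\xi|^2\big)+\frac12\int_{\partial U_j}H|\xi|^2,$$
where the mean curvature satisfies $H\geqslant(C\rho)^{-1}$. By \eqref{poincare}, both $\hD$ and its adjoint are coercive for small $\rho$. This gives $\psi_j$, with a uniform $H^1$ bound. Its components in a flat trivialization have subharmonic norms, so $\psi_j$ is bounded. As before it converges to $\psi_o$, and the mean value inequality at scale $\rho$ gives $|\psi_j|\leqslant C$.
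\end{proof}

We define the \emph{energy} and the \emph{size of the perturbation} by
$$\En_j=\int_{U_j}\big(|o_j|^2+|\tau_j|^2\big),\qquad \delta_j=w_j+\sup_{\{2\rho\leqslant r\leqslant4\rho\}}\big(|Y_j-Y_o|+|\psi_j-\psi_o|\big).$$
Then $0<\delta_j\to0$. By \eqref{gauge} and elliptic estimates up to the boundary, the configuration is $\mathcal{O}_\rho(\delta_j)$-close to the model in $C^6(\{3\rho\leqslant r\leqslant4\rho\})$. From \eqref{grad b} and \eqref{poincare}, we deduce
\begin{equation}\label{b small}
\int_{U_j}b^2\leqslant\epsilon(\rho)\En_j+\mathcal{O}_\rho(\delta_j^2).
\end{equation}

\subsection{The energy dominates the perturbation}

\begin{prop}\label{prop concentration}
We have $\delta_j^2=o_\rho(\En_j)$. In particular, $\En_j>0$ for large $j$.
\end{prop}

\begin{proof}
Suppose that $\En_j=\mathcal{O}_\rho(\delta_j^2)$ along a subsequence. We divide the various perturbations by $\delta_j$, denote their subsequential limits by dots, and show that all of these limits vanish. Smoothness across $\Sigma$ is always meant in orbifold charts.

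\emph{Step 1: the tensor $\dot o$ is smooth.} On an Einstein manifold, the Lichnerowicz Laplacian commutes with the Hessian. So $o_j$ solves the homogeneous elliptic equation $\Delta_Lo_j=n\kappa\,o_j$, with $\Delta_L=\nabla^*\nabla+\dots$. Hence $o_j/\delta_j$ converges smoothly on $\{0<r<4\rho\}$ to a solution $\dot o\in L^2(U)$.

Let $\chi_t$ be a cut-off equal to $0$ for $r\leqslant t$ and to $1$ for $r\geqslant2t$. Since $m\geqslant4$, its first two derivatives are bounded in $L^2$ as $t\to0$, and their supports shrink to $\Sigma$. Therefore $\dot o$ is a weak solution across $\Sigma$, and it is smooth.

\emph{Step 2: the tensor $\dot W$ is smooth.} Let $V$ be the gradient of a component $Y$ of $Y_j$ in a flat trivialization. The Ricci identity and the second Bianchi identity give, with a suitable sign convention for $W$,
\begin{equation}\label{transport}
\iota_VW_j=d^\nabla o_j,\qquad \nabla_VW_j-2\kappa YW_j=d^\nabla(\iota_VW_j)+o_j*W_j .
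\end{equation}
Contract the second equation with $Y_j$. We obtain a linear differential equation for $W_j$ along the gradient lines of $s$, whose source is locally $\mathcal{O}_\rho(\delta_j)$. Since $|W_j|\leqslant\delta_j$ for $r\geqslant\rho/2$, the tensors $W_j/\delta_j$ are locally bounded on $M_o\setminus\Sigma$. They solve the elliptic equation $\nabla^*\nabla W_j=\mathrm{Rm}*W_j$, so they converge smoothly to some $\dot W$.

By Step 1, the limit of \eqref{transport} gives $\nabla_{\partial_r}(A^2\dot W)=\mathcal{O}(r)$, where $A=\sin r$ or $\sinh r$. Hence $\dot W=\mathcal{O}(r^{-2})$.

When $m=4$ we can improve this bound. The first equation of \eqref{transport} shows that the components of $\dot W$ with an index along the axis are bounded, and that those with an index $\partial_r$ are $\mathcal{O}(r^{-1})$. The remaining components form an algebraic curvature tensor on a space of dimension $3$. It is determined by its Ricci contraction, which is $\mathcal{O}(r^{-1})$ because $\dot W$ is trace-free. So $\dot W=\mathcal{O}(r^{-1})$.

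In every case $\dot W=\mathcal{O}(r^{-a})$ with $a<m-2$. Its singularity is thus removable, and $\dot W$ is smooth on $M_o$.

\emph{Step 3: $\dot W=0$.} Let $\mathfrak{g}\cong\Lambda^2TM_o\oplus TM_o$ be the bundle of skew endomorphisms of $\mathbb{R}\oplus TM_o$, with the flat connection induced by \eqref{tractor}. We view $\dot W$ as a $\mathfrak{g}$-valued $2$-form. It is closed by the two Bianchi identities. For the natural positive metric on $\mathfrak{g}$, as in \cite{mm}, the two components of its codifferential are its divergence and its Ricci contraction. Both vanish, so $\dot W$ is harmonic.

On $\{r>\rho\}$, the form $\dot W$ is the variation of the curvature of \eqref{tractor} in the direction $\dot h$, which exists by \eqref{gauge}. So it is exact there. The relative cohomology of $(M_o,\{r>\rho\})$ with coefficients in $\mathfrak{g}$ vanishes in degrees less than $m$. Hence $\dot W$ is exact on $M_o$, and it vanishes. It follows that $w_j=o_\rho(\delta_j)$, and that $\dot h=0$ on $\{r\geqslant\rho\}$.

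\emph{Step 4: $\dot Y=0$ and $\dot\psi=0$.} The spinor-valued $1$-form $\tau_j$ satisfies $e_l\cdot\tau_{j,l}=0$ and $d^{\hn}\tau_j=W_j*\psi_j$. These equations imply a first order elliptic system of Dirac type. So $\tau_j/\delta_j$ converges smoothly away from $\Sigma$ to some $\dot\tau\in L^2(U)$, which extends smoothly across $\Sigma$ as in Step 1. Since $\dot W=0$, both $(0,\dot o)$ and $\dot\tau$ are closed for the flat connections $\hn$.

The bounds on $o_j$, $\tau_j$ and $h_j$, together with the boundary estimates, show that $(Y_j-Y_o)/\delta_j$ and $(\psi_j-\psi_o)/\delta_j$ converge uniformly on the collar $\{2\rho\leqslant r\leqslant4\rho\}$. Since $\dot h=0$, their limits satisfy
$$\hn(\dot Y,\nabla\dot Y)=(0,\dot o),\qquad\hn\dot\psi=\dot\tau .$$
The inclusion of the collar in $U$ induces an isomorphism on orbifold fundamental groups. These primitives therefore extend to $U$. The extensions solve $\Delta\dot Y+n\kappa\dot Y=\tr\dot o=0$ and $\hD\dot\psi=e_l\cdot\dot\tau_l=0$, with homogeneous boundary conditions. They vanish by Lemma \ref{lem solve}.

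We have shown that $\delta_j=o_\rho(\delta_j)$, a contradiction.
\end{proof}

\section{Obstructions to the desingularization}

We keep the setting of Section \ref{sec energy}. Choose a cut-off function $\zeta(r)$ equal to $0$ for $r\leqslant3\rho$ and to $1$ for $r\geqslant\frac72\rho$, and set
$$\tilde g_j=g_o+\zeta h_j,\qquad\tilde Y_j=Y_o+\zeta(Y_j-Y_o),\qquad\tilde\psi_j=\psi_o+\zeta(\psi_j-\psi_o).$$
Then $\tilde g_j$ is an orbifold metric on $M_o$. These data define a configuration on $U$ which is $\mathcal{O}_\rho(\delta_j)$-close to the model and agrees with the exact one near $\partial U$. Its errors are supported in the interior of $U$.

We call a quantity \emph{negligible} if it is bounded by $\epsilon(\rho)\En_j+o_\rho(\En_j)$. By Proposition \ref{prop concentration}, every term $\mathcal{O}_\rho(\delta_j^2)$ is negligible.

\begin{prop}\label{prop transfer}
Let $U'$ be a component of $U$, and let $U_j'$ be the corresponding part of $U_j$. For every balance law with symbol \eqref{good symbol}, the quantity
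$$\int_{U_j'}\mathsf{Q}+c\big(\Vol(U_j',g_j)-\Vol(U',\tilde g_j)\big)-c'\int_{U'}\tr E(\tilde g_j)$$
is negligible.
\end{prop}

\begin{proof}
The flux of $J$ through the boundary is the same for the two configurations. On $U_j'$ the errors vanish, and $\int\mathsf{R}$ is negligible by Lemma \ref{lem solve} and \eqref{b small}. So the flux equals $\int_{U_j'}(\mathsf{Q}+c)$ up to a negligible term.

On $U'$, the terms $\mathsf{Q}$ and $\mathsf{R}$ are $\mathcal{O}_\rho(\delta_j^2)$. At the same cost we may replace $\sq,\Xi,\chi$ by their values on the model. By Lemma \ref{lem bianchi}, the flux then equals
$$c\Vol(U',\tilde g_j)+\int_{U'}\big\langle E(\tilde g_j),\ c'g_o+G\delta^*X\big\rangle+\mathcal{O}_\rho(\delta_j^2).$$
The contracted Bianchi identity gives $\dv_{g_o}GE(\tilde g_j)=\mathcal{O}_\rho(\delta_j^2)$. After an integration by parts, the term containing $X$ is therefore $\mathcal{O}_\rho(\delta_j^2)$.
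\end{proof}

\subsection{The volume formula}

\begin{thm}\label{thm formula}
Let $(M_o,g_o)$ be a closed singular orbifold of constant curvature $\kappa=\pm1$ with smooth singular set, and let $(M_j,g_j)$ be as in Section \ref{sec energy}, without spinors. Up to a negligible term,
$$\Vol(M_o,g_o)-\Vol(M_j,g_j)=\sum_{U'}\frac1{(n-1)(m-2)}\int_{U_j'}\Big(\frac{2k+m-2}m\,|o_j^0|^2-\kappa\,|o_j^\perp|^2\Big).$$
\end{thm}

\begin{proof}
On each component, add $c=(n-1)(m-2)$ times the law (L2) to the law (L1) with
$$q_0=\frac{2k+m-2}m,\qquad q_1=-\kappa .$$
The coefficient of $F^0$ vanishes, because $(m-1)(2k+m-2)=km+(n-1)(m-2)$. With $c'=\kappa(m-2)/2$, the coefficient of $E$ is
$$-\kappa g_\Sigma=c'g_o+\kappa\big(g_N-\tfrac m2g_o\big).$$
So Proposition \ref{prop transfer} applies. Divide by $m-2$ and sum over the components. Since $\tilde g_j=g_j$ outside $U$, we find, up to a negligible term,
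$$\sum_{U'}\frac1{m-2}\int_{U_j'}\mathsf{Q}+(n-1)\big(\Vol(M_j,g_j)-\Vol(M_o,\tilde g_j)\big)=\frac\kappa2\int_{M_o}\tr E(\tilde g_j).$$
By the first variation of the scalar curvature and of the volume, the right-hand side equals
$$-(n-1)\big(\Vol(M_o,\tilde g_j)-\Vol(M_o,g_o)\big)+\mathcal{O}_\rho(\delta_j^2).$$
This proves the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm volume}]
If the theorem fails, there is a sequence as in Section \ref{sec energy} with $\Vol(M_j,g_j)\geqslant\Vol(M_o,g_o)$. If $\kappa=-1$, both terms in Theorem \ref{thm formula} have positive coefficients. If $\kappa=1$, then $k=0$ and $o^\perp=0$. In both cases,
$$\Vol(M_o,g_o)-\Vol(M_j,g_j)\geqslant\big(C^{-1}-\epsilon(\rho)-o_\rho(1)\big)\En_j .$$
For $\rho$ small and $j$ large the right-hand side is positive, a contradiction.
\end{proof}

\subsection{The spinorial obstruction}

\begin{proof}[Proof of Theorem \ref{thm spin}]
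Suppose that such a sequence exists, and include the spinors in the construction of Section \ref{sec energy}. On each component, consider the law
$$2(m-2)\,(\mathrm{L3})-(m-2)(k+1)\,(\mathrm{L4})+(\mathrm{L1}),\qquad\text{with }q_0=k\text{ and }q_1=1 .$$
The coefficient of $\theta^0$ vanishes. So does that of $F^0$, which equals
$$-(m-2)+(m-2)(k+1)-(m-1)k+k .$$
The coefficient of $E$ is $\frac{m-2}2g_o+g_\Sigma=-(g_N-\frac m2g_o)$. Proposition \ref{prop transfer} applies with $c=0$, and it shows that
\begin{equation}\label{final}
\int_{U_j'}\Big(2(m-2)|\tau_j|^2+k|o_j^0|^2+|o_j^\perp|^2\Big)
\end{equation}
is negligible. If $k\geqslant1$, the integral \eqref{final} bounds the energy of $U_j'$.

If $k=0$, then $\V$ is a line and we regard $Y_j$ as a function. The tensor $o_j$ is trace-free and divergence-free. Moreover, $\hn\mathcal{Z}=2\mathsf{b}(\tau_j,\psi_j)$ gives $|\nabla N-Zg_j|\leqslant C|\tau_j|$. Hence
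$$\dv\big(o_j(\sn)\big)=\langle o_j,\nabla N\rangle-|o_j|^2\leqslant C|\tau_j|^2-\tfrac12|o_j|^2 .$$
The flux of $o_j(\sn)$ through the boundary is $\mathcal{O}_\rho(\delta_j^2)$. So $\int_{U_j'}|o_j|^2\leqslant C\int_{U_j'}|\tau_j|^2+\mathcal{O}_\rho(\delta_j^2)$, and the energy of $U_j'$ is negligible in this case as well.

Summing over the components, we obtain $\En_j\leqslant(\epsilon(\rho)+o_\rho(1))\En_j$. For $\rho$ small and $j$ large this contradicts $\En_j>0$.
\end{proof}

\appendix

\section{A gauge controlled by the Weyl curvature}

Let $\mathfrak{g}$ be the flat bundle of local Killing fields of $g_o$, which is the bundle used in the proof of Proposition \ref{prop concentration}. Let $\Omega=\{r>3\rho/4\}$. Since $m\geqslant3$, the fundamental group of $\Omega$ is the orbifold fundamental group of $M_o$. We claim that
\begin{equation}\label{rigid}
H^1(\Omega;\mathfrak{g})=0 .
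\end{equation}
If $\kappa=1$, this holds because the group is finite. If $\kappa=-1$, it is the Calabi-Weil theorem: $H^1(\Lambda;\mathfrak{so}(n,1))=0$ for every cocompact lattice $\Lambda\subset O(n,1)$ with $n\geqslant3$ \cite{wei}.

\begin{lem}\label{lem gauge}
After composing $\Phi_j$ with diffeomorphisms which converge smoothly to the identity, the estimate \eqref{gauge} holds.
\end{lem}

\begin{proof}
By elliptic estimates, all derivatives of $W_j$ are $\mathcal{O}_\rho(w_j)$ on $\{r\geqslant2\rho/3\}$. Cover $\Omega$ by finitely many small convex balls $B_\alpha$ whose doubles lie in that region and such that each $B_\alpha\cap\Omega$ is connected.

Normal coordinates of $g_j$, followed by the exponential map of $\X^n$, give charts $\varphi_\alpha:2B_\alpha\to\X^n$. We choose them to converge to isometric charts $\varphi^o_\alpha$ of $g_o$. The curvature of $g_j$ differs from constant curvature $\kappa$ by $W_j$. By the Jacobi equation, the $\varphi_\alpha$ are therefore isometries up to $\mathcal{O}_\rho(w_j)$ in every $C^p$ norm. On the overlaps,
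$$\varphi_\alpha=\gamma_{\alpha\alpha'}\varphi_{\alpha'}+\mathcal{O}_\rho(w_j)$$
for isometries $\gamma_{\alpha\alpha'}$ of $\X^n$. These converge to the transition maps $\gamma^o_{\alpha\alpha'}$ of the $\varphi_\alpha^o$, and they satisfy the cocycle relation up to $\mathcal{O}_\rho(w_j)$.

Consider the \v{C}ech cochain $a_j=\big(\log(\gamma_{\alpha\alpha'}(\gamma^o_{\alpha\alpha'})^{-1})\big)$ of the cover of $\Omega$, with values in $\mathfrak{g}$. By the implicit function theorem, we can compose the $\varphi_\alpha$ with isometries tending to the identity so that $a_j$ is orthogonal to the coboundaries. Its differential is $\mathcal{O}_\rho(w_j+|a_j|^2)$. By \eqref{rigid}, the differential is injective on the orthogonal complement of the coboundaries. Hence $a_j=\mathcal{O}_\rho(w_j)$.

The maps $(\varphi_\alpha^o)^{-1}\varphi_\alpha$ now converge to the identity and agree on the overlaps up to $\mathcal{O}_\rho(w_j)$. Taking their center of mass with respect to a partition of unity, we obtain an embedding $\Psi_j$ of $\Omega$ such that $\Psi_j^*g_o-\Phi_j^*g_j=\mathcal{O}_\rho(w_j)$. We cut $\Psi_j$ off to the identity near $\partial\Omega$ and replace $\Phi_j$ by $\Phi_j\circ\Psi_j^{-1}$.
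\end{proof}

\end{document}
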